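# Hölder regularity of the spectrum of all smooth area-preserving flows with simple saddles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider locally Hamiltonian flows with non-degenerate fixed points and at least one saddle on compact surfaces. On *every* minimal component of *every* such flow, we prove a power saving in $L^2$ for twisted ergodic integrals at all non-zero frequencies. Spectral measures of smooth observables are therefore Hölder away from zero. No Diophantine condition is imposed, saddle connections are allowed, and the exponent is determined by the frequency and by the number and eigenvalues of the saddles. For typical minimal flows, whose spectrum is known to be singular, we show that the lower local dimension of the spectrum lies strictly between $0$ and $1$ almost everywhere, while the upper local dimension tends to $1$ at high frequencies. The proof of the main theorem replaces renormalization by a local Gowers-type norm, which ignores the shear of the flow and detects only its curvature.

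---

Most of what is known about the spectrum of smooth area-preserving surface flows concerns *typical* flows. Frączek, Kanigowski and Ulcigrai [FKU] proved that a typical minimal flow with simple saddles has singular spectrum in any genus. Their proof, like the known estimates on mixing rates, uses renormalization to control a non-integrable cocycle, the shear. Such control depends on arithmetic properties of the flow. This leaves two natural questions. How large is the spectrum? And does any quantitative spectral property hold for *all* flows?

For translation flows, of which our flows are singular time changes, Hölder bounds on spectral measures hold for typical parameters [BS, Fo]. They cannot hold for all parameters, since some minimal translation flows have eigenvalues. We show that one simple saddle removes every exception (Theorem 1). We then return to the typical flows of [FKU] and show that their spectrum is a fractal measure whose dimension is not constant (Theorem 2).

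## 1. Main results and background

### 1.1. Background material

**1.1.1. Locally Hamiltonian flows.** Let $M$ be a closed connected orientable surface with a smooth area form $\omega$. A smooth flow $(\varphi_t)$ preserving $\omega$ is called *locally Hamiltonian*. We assume that its fixed points are non-degenerate, so each is a center or a simple saddle.

The surface then splits into finitely many regions filled by closed orbits and finitely many *minimal components* (see [Zo]). In a minimal component, every half-orbit that does not tend to a saddle is dense. A minimal component need not be ergodic for the area.

**1.1.2. Typicality.** The class $\mathcal U_{\min}$ consists of the flows in genus at least two that have only simple saddles and no saddle loop homologous to zero. *Typical* refers to the Lebesgue measure class on periods, as in [FKU, §1.1.3].

**1.1.3. Spectral notions.** The spectral measure $\sigma_g$ of $g\in L^2$ is defined by $\langle g\circ\varphi_t,g\rangle=\int e^{it\theta}\,d\sigma_g(\theta)$. We write $\sigma$ for a finite measure in the maximal spectral type on zero-mean functions. Its local dimensions are
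$$\underline{\dim}(\theta)=\liminf_{r\to0}\frac{\log\sigma([\theta-r,\theta+r])}{\log r},\qquad \overline{\dim}(\theta)=\limsup_{r\to0}\frac{\log\sigma([\theta-r,\theta+r])}{\log r}.$$
Up to $\sigma$-null sets, they do not depend on the choice of $\sigma$.

### 1.2. Hölder regularity for all flows

**1.2.1. The main result.**

**Theorem 1** (Hölder spectrum without arithmetic conditions). *Let $(\varphi_t)$ be any locally Hamiltonian flow with non-degenerate fixed points and at least one saddle, and let $M'$ be any minimal component. There are $c,C>0$, where $c$ depends only on the number of saddles and their eigenvalues, with the following property. Put*
$$\alpha(\theta)=c\min\{1,|\theta|^3\}.$$
*Then for all $g\in C^1(M)$, $\theta\neq0$ and $t\ge1$,*
$$\Big\|\frac1t\int_0^t e^{-i\theta s}\,g\circ\varphi_s\,ds\Big\|^2_{L^2(M')}\le C\|g\|_{C^1}^2\,t^{-\alpha(\theta)}.\tag{1.1}$$
*Moreover, for the flow restricted to $M'$ and $0<r\le1$,*
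$$\sigma_g([\theta-r,\theta+r])\le C\|g\|_{C^1}^2\,r^{\alpha(\theta)}.\tag{1.2}$$

The theorem covers mixing flows (such as Arnold flows over any irrational rotation), non-mixing flows and non-ergodic flows. The last case shows that the frequency $0$ must be excluded. The estimates are uniform over all $|\theta|\ge1$.

**Corollary 1.1.** *In the setting of Theorem 1, let $\theta_0>0$.*

1. *$\sigma$ gives no mass to subsets of $\{|\theta|\ge\theta_0\}$ of Hausdorff dimension less than $\alpha(\theta_0)$. Thus $\underline{\dim}(\theta)\ge\alpha(\theta)$ for $\sigma$-a.e. $\theta\ne0$.*
2. *If $g\in C^1(M)$, $h\in L^2(M')$ and $\sigma_h$ is carried by $\{|\theta|\ge\theta_0\}$, then for $t\ge1$*
$$\frac1t\int_0^t|\langle g\circ\varphi_s,h\rangle|^2ds\le C\|g\|_{C^1}^2\|h\|_2^2\,t^{-\alpha(\theta_0)}.$$

**1.2.2. Previous results on continuity of the spectrum.** Weak mixing under logarithmic singularities was studied by Frączek and Lemańczyk over rotations [FL], and proved by Ulcigrai over almost every interval exchange [U1]. The closest predecessor of Theorem 1 is the recent weak mixing theorem of Kanigowski, Okunev and Zelada for area-preserving flows [KOZ].

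For typical flows with saddle loops homologous to zero, Ravotti [Ra] proved logarithmic decay of correlations, which gives a logarithmic modulus of continuity. Lower bounds on mixing rates are in [LL]. Fayad, Forni and Kanigowski [FFK] obtained Lebesgue spectrum on the torus for a sufficiently degenerate fixed point and typical rotation numbers.

Hölder bounds for typical translation flows and interval exchanges are due to Bufetov and Solomyak [BS], Forni [Fo], and Avila, Forni and Safaee [AFS]. They quantify the weak mixing theorem of Avila and Forni [AF]. We know of no earlier polynomial bound of this kind for flows with simple saddles, even typical ones.

### 1.3. The dimension of the spectrum of typical flows

**1.3.1. The second result.** Singularity of the spectrum was proved in [CFKU] for typical genus two flows with isomorphic saddles, and in [FKU] for typical flows in $\mathcal U_{\min}$. The following theorem sharpens these results, using the towers built in [FKU] as an input.

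**Theorem 2** (fractal spectrum of typical flows). *For a typical flow in $\mathcal U_{\min}$, in any genus at least two:*

1. *$0<\underline{\dim}(\theta)<1$ for $\sigma$-a.e. $\theta$;*
2. *for every $\varepsilon>0$ there is $R$ such that $\overline{\dim}(\theta)\ge1-\varepsilon$ for $\sigma$-a.e. $\theta$ with $|\theta|\ge R$.*

The support of $\sigma$ is unbounded, so the local dimension of $\sigma$ is not almost everywhere equal to a constant.

**1.3.2. Open questions.** We do not treat degenerate saddles, and we make no attempt to optimize $\alpha(\theta)$. We do not know whether $\underline{\dim}=\overline{\dim}$ almost everywhere for typical flows.

## 2. Special flows results and reduction

### 2.1. Special flows over circle exchanges

Let $\Sigma\subset\mathbb T=\mathbb R/\mathbb Z$ consist of $d\ge1$ points, with $0\in\Sigma$. A *circle exchange* is a bijection $T$ of $\mathbb T$ that acts as a translation on each component of $\mathbb T\setminus\Sigma$. Every interval exchange transformation (IET) is of this form. We write
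$$\rho(x)=\operatorname{dist}(x,\Sigma),\qquad \rho_n(x)=\min_{0\le i<n}\rho(T^ix),\qquad S_nf=\sum_{0\le i<n}f\circ T^i .$$
The maps $T,\dots,T^n$ are translations on the open arc of radius $\rho_n(x)$ around $x$.

We consider positive roofs $f\in C^2(\mathbb T\setminus\Sigma)$ such that
$$A^{-1}\rho^{-2}-B\le f''\le A\rho^{-2}+B\tag{2.1}$$
for some $A,B\ge1$. Integrating gives $|f'|\le C/\rho$ and $f\le C\log(1/\rho)$. The special flow $(T^f_t)$ moves points of $\{(x,s):0\le s<f(x)\}$ upwards at unit speed, with $(x,f(x))$ glued to $(Tx,0)$.

### 2.2. Results for special flows

**Theorem 3.** *Let $T$ be a circle exchange without periodic points and let $f$ satisfy (2.1). There are $c=c(d,A)>0$ and $C=C(T,f)$ with the following property. If $g$ is $C^1$ on $\{x\notin\Sigma,\ 0\le s\le f(x)\}$, with $|g|\le1$ and $|\partial_xg|\le1/\rho$, then*
$$\Big\|\frac1t\int_0^te^{-i\theta s}g\circ T_s^f\,ds\Big\|_2^2\le C\,t^{-c\min\{1,|\theta|^3\}}\qquad(\theta\ne0,\ t\ge1).$$

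For typical flows we use the class $\mathrm{SymLog}(T)$ of [FKU]. Its elements are the roofs $f=f^{\rm p}+f_0$, where $f_0$ is piecewise absolutely continuous and $f^{\rm p}$ is a non-zero sum of one-sided logarithmic singularities at the endpoints of $T$, with equal total weights on the left and on the right.

**Theorem 4.** *For every irreducible permutation and almost every IET $T$, the following holds for every $f\in\mathrm{SymLog}(T)$.*

1. *The flow $(T_t^f)$ satisfies $\underline{\dim}(\theta)<1$ for $\sigma$-a.e. $\theta$.*
2. *Suppose also that $f$ is $C^2$ off $\Sigma$, that $-B\le f''\le B\rho^{-2}$, and that $f''\ge B^{-1}\rho^{-2}$ in a one-sided neighbourhood of some point of $\Sigma$. Then conclusion (2) of Theorem 2 holds.*

### 2.3. Reduction to the special flows results

*Proof of Theorem 1.* Close up a recurrent orbit to obtain a simple closed transversal in $M'$, and parametrize it by the normalized invariant transverse measure. Let $\Sigma$ be the set of its points whose orbits run into a saddle before returning. There are at most two such points per saddle. There is at least one, since otherwise $M$ would be a torus without fixed points. The return map $T$ is a circle exchange without periodic points, and the flow on $M'$ is the special flow under the return time $f$.

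By the isochore Morse lemma [CV], near a saddle there are coordinates in which $\omega=dp\wedge dq$ and the Hamiltonian is $\Psi(pq)$, with $\Psi'(0)\neq0$. The time needed to go from $|q|=\epsilon$ to $|p|=\epsilon$, or conversely, is
$$\log(\epsilon^2/|pq|)\,/\,|\Psi'(pq)|.$$
Orbits starting just to one side of a point of $\Sigma$ cross at least one saddle sector before returning. They cross each sector at most once, as otherwise they would be periodic. Hence on each side of each point of $\Sigma$,
$$f=a\log(1/\rho)+b,$$
with $a,b$ smooth up to that point. The value of $a$ there is a non-empty sum of inverse moduli of saddle eigenvalues, each saddle occurring at most four times. This gives (2.1), with $A$ depending only on the saddle data.

In these coordinates $|pq|\asymp\rho(x)$, and entrance times have derivative $O(1/\rho)$. The explicit form of the flow then gives $|\partial_x(g\circ\varphi_s)(x)|\le C\|g\|_{C^1}/\rho(x)$ for $0\le s\le f(x)$. So Theorem 3 implies (1.1).

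The left side of (1.1) equals $\int\operatorname{sinc}^2(t(\theta'-\theta)/2)\,d\sigma_g(\theta')$, where $\operatorname{sinc}y=\sin y/y$. Taking $t=1/r$ gives (1.2). ∎

*Proof of Corollary 1.1.* By (1.2), the sets in (1) are $\sigma_g$-null for a dense set of $g$, hence $\sigma$-null. The bound on $\underline{\dim}$ follows because $\{\underline{\dim}<a\}$ has Hausdorff dimension at most $a$.

Part (2) is the standard argument of [St]. The left side is at most $C\sum_Q\sigma_g(Q)\sigma_h(Q)$, where $Q$ runs over a grid of intervals of length $1/t$. Now apply (1.2). ∎

*Proof of Theorem 2.* A typical flow in $\mathcal U_{\min}$ is ergodic. It is a special flow over a typical IET under a roof in $\mathrm{SymLog}(T)$ [FKU, §2.3]. The normal form above gives the extra hypotheses of Theorem 4(2). Apply Theorem 4 and Corollary 1.1. ∎

## 3. Strategy and outline

### 3.1. Strategy of the proof of Hölder regularity

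**3.1.1. Approximate eigenfunctions.** A large twisted integral produces a function $u$ with $|u|\le1$ and $u\circ T\approx e^{i\theta f}u$, whose Fourier coefficients are not small. We show that they must be polynomially small.

**3.1.2. Shear and curvature.** As in Katok's proof of non-mixing [Ka], any interval of length $w$ has a subinterval of comparable length that returns to it by a translation $T^n$. This relates $u$ to a nearby translate of itself, through the phase $\theta S_nf$.

The *shear* $wS_nf'$ of this return may be unbounded, and bounding it is what normally requires arithmetic. The *curvature* $w^2S_nf''$ behaves much better. It is bounded above because $\sum k^{-2}$ converges. As in Kochergin's work [Ko], it involves essentially no cancellation.

**3.1.3. A norm that does not see shear.** We measure $u$ at scale $w$ by a local version of the Gowers $U^2$ norm [Go]. This norm is unchanged when $u$ is multiplied by a linear phase. It satisfies a maximum principle across scales, and a return with curvature of order one improves that principle by a definite factor. Accumulating one small gain per scale is in the spirit of Dolgopyat's method [Do]. Making one of the two increments in the norm shorter by a factor $|\theta|$ gives uniformity at high frequencies.

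**3.1.4. Cylinders.** A suitable return can be missing only if the interval lies deep inside an almost periodic cylinder. We show that each cylinder supplies such returns on a fixed fraction of the scales it occupies. Hence, around *every* point, a fixed fraction of all scales gives a gain.

### 3.2. Strategy for typical flows

The rigidity times of [FKU] occur at a positive proportion of scales. A Riesz product argument turns this into a dimension deficit.

At high frequency, the local horizontal frequency of $g\circ T^f_t$ records the shear, and by convexity the shear almost determines $t$. Different time blocks are therefore almost orthogonal, which pushes the dimension towards $1$. This resembles Tsujii's transversality argument for expanding semiflows [Ts].

### 3.3. Organization of the rest of the paper

Section 4 proves the one-scale gain and Section 5 finds the scales where it applies. Theorem 3 is proved in Section 6 and Theorem 4 in Section 7.

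## 4. A criterion for the decay of local box norms

We write $\mathbb E$ for normalized Lebesgue averages, and view functions on $\mathbb T$ as periodic functions on $\mathbb R$.

### 4.1. Local box norms

Fix a measurable $u$ with $|u|\le1$, and $0<\beta\le1$. For $x\in\mathbb R$ and $w>0$ put
$$v_{z,z'}(y)=u(x+y+z)\,\overline{u(x+y+z')},\qquad \mathcal N(x,w)=\mathbb E_{z,z'\in[0,\beta w]}\big|\mathbb E_{y\in[0,w]}v_{z,z'}(y)\big|^2\in[0,1].$$
For an integer $K\ge2$, cut each of $[0,w]$ and $[0,\beta w]$ into $K$ equal *cells*, and set
$$\mathcal N_K(x,w)=\max_{0\le i,j<K}\mathcal N\Big(x+\frac{(i+j\beta)w}{K},\,\frac wK\Big).$$
All base points in this maximum lie in $[x,x+2w]$.

**Lemma 4.1** (maximum principle). *Let $Z,Z'\subset[0,\beta w]$ be unions of cells, and let $Y\subset[0,w]$ be an interval covered by $l$ cells. Then*
$$\Big(\mathbb E_{z\in Z,\,z'\in Z'}\Big|\int_Yv_{z,z'}(y)\,dy\Big|^2\Big)^{1/2}\le\frac{lw}K\,\mathcal N_K(x,w)^{1/2}.$$
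*In particular, $\mathcal N(x,w)\le\mathcal N_K(x,w)$.*

*Proof.* By the triangle inequality in $Y$ and averaging over cells in $Z$ and $Z'$, we may assume that $Z$ and $Z'$ are single cells and that $Y$ lies in one cell $Y_0$. Put
$$k_Z(y,y')=\mathbb E_{z\in Z}\,u(x+y+z)\,\overline{u(x+y'+z)}.$$
The square of the left side is
$$\iint_{Y\times Y}k_Z\,\overline{k_{Z'}}\ \le\ \|k_Z\|_{L^2(Y_0^2)}\,\|k_{Z'}\|_{L^2(Y_0^2)}.$$
Expanding the square shows that $\|k_Z\|^2_{L^2(Y_0^2)}$ is $(w/K)^2$ times one of the terms defining $\mathcal N_K(x,w)$. The same holds for $Z'$. ∎

### 4.2. Curved returns

**Definition 4.2** (curved return). Let $D\ge1$. An interval $J$ of length $w$ has a *$D$-curved return* if there are $n\ge1$ and an interval $J'\subset J$ of length $w/D$ such that $\rho_n>0$ on $J'$, $T^nJ'\subset J$, and
$$D^{-1}\le w^2S_nf''\le D,\qquad S_nf\le w^{-3}\qquad\text{on }J'.$$

Given $D$ and $\theta\neq0$, from now on we take
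$$\beta=\frac{\min\{1,|\theta|^{-1}\}}{2D},\qquad \lambda=|\theta|\beta=\frac{\min\{1,|\theta|\}}{2D}.\tag{4.1}$$
We consider functions $u$ on $\mathbb T$ such that
$$|u|\le1,\qquad |u\circ T-e^{i\theta f}u|\le\eta f\quad\text{a.e.}\tag{4.2}$$
Iterating gives $|u\circ T^n-e^{i\theta S_nf}u|\le\eta\,S_nf$.

**Proposition 4.3** (gain from a curved return). *There are $c_1,C_1>0$, depending only on $D$, with the following property. Let $u$ satisfy (4.2) and let $K\ge C_1\lambda^{-2}$ be a multiple of $4$. If $[x,x+w]$ has a $D$-curved return, then*
$$\mathcal N(x,w)\le(1-c_1\lambda^2)\,\mathcal N_K(x,w)+C_1\eta^2w^{-6}.$$

*Proof.* All constants in this proof depend only on $D$. Put $\eta'=\eta w^{-3}$ and rescale $[x,x+w]$ to $[0,1]$. We obtain intervals $J'$ and $J'+\delta$ in $[0,1]$, of length $1/D$, and a function $\psi$ with $D^{-1}\le\psi''\le D$, such that
$$|u(y+\delta)-e^{i\theta\psi(y)}u(y)|\le\eta'\qquad\text{for a.e. }y\in J'.\tag{4.3}$$
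Let $Z$ and $Z'$ be the last and the first quarter of $[0,\beta]$, and let $\|\cdot\|$ be the normalized $L^2$ norm on $Z\times Z'$. Define the following functions of $(z,z')$:
$$\Phi(y)=\int_0^yv_{z,z'},\qquad m=\Phi(1),\qquad V(y)=\Phi(y)-ym.$$

*Step 1: if $\|m\|$ is almost maximal, then $V$ is small.* We have the identity
$$\|V(y)\|^2=(1-y)\|\Phi(y)\|^2+y\|m-\Phi(y)\|^2-y(1-y)\|m\|^2 .$$
Lemma 4.1 gives
$$\|\Phi(y)\|\le\big(y+\tfrac1K\big)\mathcal N_K^{1/2},\qquad \|m-\Phi(y)\|\le\big(1-y+\tfrac1K\big)\mathcal N_K^{1/2},\qquad \|m\|^2\le\mathcal N_K .$$
Hence
$$\sup_y\|V(y)\|^2\le\tfrac14\big(\mathcal N_K-\|m\|^2\big)+\tfrac2K\,\mathcal N_K.\tag{4.4}$$

*Step 2: the return prevents $V$ from being small.* Let $Y$ be the left half of $J'$. Since $\beta\le1/(2D)$, we have $Y+[0,\beta]\subset J'$. By (4.3), for $y\in Y$,
$$|v_{z,z'}(y+\delta)-e^{i\chi(y)}v_{z,z'}(y)|\le2\eta',\qquad \chi(y)=\theta\big(\psi(y+z)-\psi(y+z')\big).$$
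As $\beta/2\le z-z'\le\beta$, the derivative $\chi'$ has constant sign and
$$\frac{\lambda}{2D}\le|\chi'|\le\lambda D\le\frac12 .$$

Let $Y_1,Y_2$ be the two halves of $Y$. Integrate the relation over $Y_j$, substitute $v=m+V'$, and integrate by parts. This gives
$$\Big\|m\Big(|Y_j|-\int_{Y_j}e^{i\chi}\Big)\Big\|\le5\sup_y\|V(y)\|+2\eta',\qquad j=1,2.$$
The phase $\chi$ varies by at most $1/2$ on $Y$. Under the shift from $Y_1$ to $Y_2$ it changes by at least $\lambda|Y_1|/(2D)$, always in the same direction. Thus $\big|\int_{Y_1}e^{i\chi}-\int_{Y_2}e^{i\chi}\big|\ge c\lambda$ for every $(z,z')\in Z\times Z'$. Subtracting the expressions for $j=1,2$ gives
$$\lambda\|m\|\le C\sup_y\|V(y)\|+C\eta'.\tag{4.5}$$

*Step 3: conclusion.* By (4.4) and (4.5),
$$(1+c\lambda^2)\|m\|^2\le(1+8/K)\,\mathcal N_K+C\eta'^2 .$$
For $C_1$ large this yields $\|m\|^2\le(1-c'\lambda^2)\mathcal N_K+C\eta'^2$.

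Finally, $\mathcal N$ is the mean of sixteen terms, one for each pair of quarters of $[0,\beta]$. One of them is $\|m\|^2$, and the others are at most $\mathcal N_K$ by Lemma 4.1. ∎

## 5. Curved returns at a positive proportion of scales

Throughout this section $T$ and $f$ are as in Theorem 3. Fix $x\in\mathbb T$, let $\delta_n=\operatorname{dist}(T^nx,x)>0$, and put $\Lambda=2^{24}$.

### 5.1. Cylinder times and bad scales

**Definition 5.1.** An integer $q\ge1$ is a *cylinder time* of $x$ if, with $r=\rho_q(x)$,
$$\delta_q\le r/\Lambda\qquad\text{and}\qquad\delta_k>r/4\quad\text{for }0<k<q.$$
A scale $w>0$ is *bad for $x$* if $\delta_q\le w\le r^{3/4}\delta_q^{1/4}$ for some cylinder time $q$.

**Lemma 5.2** (counting bad scales). *For every $x$ and $m$, at least $m/9$ of the scales $2^{-j}$, $0\le j<m$, are not bad for $x$.*

*Proof.* By definition, the ranges $[\delta_q,\rho_q(x)/4]$ of distinct cylinder times are disjoint. Fix one cylinder time and let $\ell=\log_2(r/\delta_q)\ge24$.

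Its range contains at most $3\ell/4+1\le\ell$ bad dyadic scales. The subrange $(r^{3/4}\delta_q^{1/4},r/4]$ contains at least $\ell/4-3\ge\ell/8$ dyadic scales. These are not bad, and they are larger than the bad scales of $q$.

So among the first $m$ dyadic scales, the bad ones are at most eight times as numerous as the others. ∎

**Lemma 5.3** (finding a cylinder time). *Suppose that $\delta_n\le w\le\rho_n(x)/\Lambda$ for some $n\ge1$. Then the least $q\ge1$ with $\delta_q\le w$ is a cylinder time, and $\rho_q(x)\ge\Lambda w$.*

*Proof.* Since $q\le n$, we have $r=\rho_q(x)\ge\Lambda w$. Suppose that $\delta_k\le r/4$ for some $0<k<q$.

Identify $\mathbb T$ with $[0,1)$, recalling that $0\in\Sigma$, and put $\tau_i=T^{i+1}x-T^ix\in\mathbb R$. If $|y-x|\le r/4$, then $T^iy-T^ix=y-x$ in $\mathbb R$ for $0\le i\le q$. Applying this to $y=T^kx$ and $y=T^qx$ gives
$$\tau_{i+k}=\tau_i=\tau_{i+q}\qquad(0\le i<q).$$
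So the word $\tau_0\cdots\tau_{q+k-1}$ has periods $k$ and $q$. By the Fine–Wilf theorem [FW], it has period $\gcd(k,q)$. Hence $\delta_k=(k/q)\delta_q\le w$, contradicting the minimality of $q$. ∎

### 5.2. Existence of curved returns

**Proposition 5.4.** *There are $D=D(d,A)$ and $w_0=w_0(T,f)>0$ such that, if $w\le w_0$ is not bad for $x$, then every interval $J\subset[x-5w,x+5w]$ of length $w$ has a $D$-curved return.*

*Proof.* We use the following bound twice. If points $y_i$ are $a$-separated and at distance at least $a$ from $\Sigma$, then
$$\sum_i\rho(y_i)^{-2}\le4d\,a^{-2}.\tag{5.1}$$

The first return map to $J$ splits $J$ into at most $d+3$ intervals with constant return time. The iterates of each of these before its return are disjoint intervals whose interiors miss $\Sigma$ [CFS, Ch. 5]. Let $J_1$ be the longest of them, $n$ its return time and $p$ its midpoint. Then $|J_1|\ge w/(d+3)$ and $n\le(d+3)/w$.

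*Case 1: $\rho_n(p)\le2\Lambda w$.* On the middle third of $J_1$, the hypothesis and (5.1) give
$$(3\Lambda w)^{-2}\le S_n(\rho^{-2})\le C(d)\,w^{-2}.$$
Since $Bn=O(1/w)$, (2.1) shows that for small $w$ the curvature $w^2S_nf''$ lies between two positive constants depending only on $d$ and $A$. Also $S_nf\le Cn\log(1/w)\le w^{-3}$. So, for $D$ large, any interval of length $w/D$ in this middle third works.

*Case 2: $\rho_n(p)>2\Lambda w$.* Then $\rho_n(x)\ge\Lambda w$. Moreover $T^n$ displaces $x$ and $p$ equally, so $\delta_n\le w$. Lemma 5.3 provides a cylinder time $q$ with $\delta_q\le w$ and $r=\rho_q(x)\ge\Lambda w$. As $w$ is not bad,
$$\delta_q<w^4/r^3.\tag{5.2}$$

The points $T^ix$, $0\le i<q$, are $r/4$-separated. Indeed, if $T^kx$ were within $r/4$ of $T^ix$ for some $i<k<q$, applying $T^{-i}$ would give $\delta_{k-i}\le r/4$. In particular $q\le4/r$.

The iterates of $T$ up to any fixed order have finitely many displacements, and none of them is zero. Since $\delta_q\le w$, it follows that $q\to\infty$ as $w\to0$, uniformly in $x$. Hence $r\to0$ uniformly as well.

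On $J$ we have $r/2\le\rho_q\le2r$, so (5.1) gives
$$\tfrac14r^{-2}\le S_q(\rho^{-2})\le64d\,r^{-2}.$$
The error term $Bq\le4B/r$ from (2.1) is negligible for small $r$. Thus $S_qf''\asymp r^{-2}$ on $J$, with constants depending only on $d$ and $A$.

Now take $l=\lceil r^2/w^2\rceil$ turns around the cylinder. By (5.2), $l\delta_q\le2w^2/r\le w/3$. So the middle third of $J$ stays in $J$ under $T^q,\dots,T^{lq}$. On this middle third,
$$S_{lq}f''\asymp l\,r^{-2}\asymp w^{-2}.$$
Finally $lq\le8w^{-2}$, so $S_{lq}f\le Cw^{-2}\log(1/w)\le w^{-3}$ for small $w$. ∎

## 6. Hölder regularity from curved returns

### 6.1. Fourier coefficients of approximate eigenfunctions

**Proposition 6.1.** *There are $c=c(d,A)>0$ and $C=C(T,f)$ such that every $u$ satisfying (4.2), with $\theta\ne0$ and $\eta>0$, obeys*
$$\sum_{k\in\mathbb Z}|\hat u(k)|^4\le C\,\eta^{\,c\min\{1,|\theta|^3\}}.$$

*Proof.* We may assume $\eta<1$. Take $D$ from Proposition 5.4, and $\beta,\lambda$ from (4.1). Let $K$ be the least power of two with $K\ge\max\{4,C_1\lambda^{-2}\}$. By Parseval's identity,
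$$\mathcal N(0,1)=\sum_{k,l}|\hat u(k)|^2|\hat u(l)|^2\,\big|\mathbb E_{z\in[0,\beta]}e^{2\pi i(k-l)z}\big|^2\ \ge\ \sum_k|\hat u(k)|^4 .$$
So it is enough to bound $\mathcal N(0,1)$.

Let $m=\lfloor\frac16\log_2(1/\eta)\rfloor$. Starting from $(x_1,w_1)=(0,1)$, we construct pairs $(x_i,w_i)$ as follows, for as long as $w_i>2^{-m}$.

- If $[x_i,x_i+w_i]$ has a $D$-curved return, we make a *long step*. Put $w_{i+1}=w_i/K$ and let $x_{i+1}$ realize $\mathcal N_K(x_i,w_i)$. Since $\eta^2w_i^{-6}\le\eta$, Proposition 4.3 gives
$$\mathcal N(x_i,w_i)\le(1-c_1\lambda^2)\,\mathcal N(x_{i+1},w_{i+1})+C_1\eta .$$
- Otherwise we make a *short step*. Put $w_{i+1}=w_i/2$ and let $x_{i+1}$ realize $\mathcal N_2(x_i,w_i)$. Lemma 4.1 gives $\mathcal N(x_i,w_i)\le\mathcal N(x_{i+1},w_{i+1})$.

Let $x_*$ be the last point constructed. Since $0\le x_{i+1}-x_i\le2w_i$, we have $0\le x_*-x_i\le4w_i$ for all $i$. By Proposition 5.4, a short step can occur only when $w_i>w_0$ or $w_i$ is bad for $x_*$.

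Each long step accounts for $\log_2K$ dyadic scales. By Lemma 5.2, the number of long steps is therefore at least $(m/9-j_0)/\log_2K$, where $j_0$ depends only on $w_0$. As $\mathcal N\le1$,
$$\mathcal N(0,1)\le(1-c_1\lambda^2)^{(m/9-j_0)/\log_2K}+C_1m\eta .$$
Since $\lambda^2/\log_2K\ge c\min\{1,|\theta|^3\}$, the proposition follows. ∎

### 6.2. Concluding the proof

*Proof of Theorem 3.* Set
$$G=\frac1t\int_{-t}^t\Big(1-\frac{|s|}t\Big)e^{-i\theta s}\,g\circ T_s^f\,ds .$$
The quantity to be estimated is $\langle G,g\rangle$. Along every complete orbit we have $|G|\le1$ and $|G\circ T^f_s-e^{i\theta s}G|\le2|s|/t$.

Hence $u(x)=G(x,0)$ satisfies (4.2) with $\eta=2/t$. Since $f\in L^2$, we also get, up to normalization of the measure,
$$\langle G,g\rangle=\int_{\mathbb T}u\,\overline\phi\,dx+O(1/t),\qquad\text{where }\ \phi(x)=\int_0^{f(x)}e^{-i\theta s}g(x,s)\,ds .$$

Uniformly in $\theta$, we have $|\phi|\le C\log(1/\rho)$ and $|\phi'|\le|f'|+f/\rho\le C\log(1/\rho)/\rho$. Removing the $1/|k|$-neighbourhood of $\Sigma$ and integrating by parts gives
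$$|\hat\phi(k)|\le C\,\frac{\log^2(2+|k|)}{1+|k|}.$$
Thus $\|\hat\phi\|_{\ell^{4/3}}\le C$, and Hölder's inequality gives $|\int u\overline\phi|\le C\|\hat u\|_{\ell^4}$. Proposition 6.1 concludes the proof. ∎

## 7. The dimension of the spectrum of typical flows

### 7.1. Input from Rauzy–Veech induction

We use the following two facts. They hold for almost every IET $T$ and every $f\in\mathrm{SymLog}(T)$. Both concern visits of the invertible Rauzy–Veech–Zorich induction to sets of positive measure for its finite ergodic invariant measure.

**(R1)** ([U2], in the form of [FKU, Proposition 8.1].) There is such a set with the following properties at its visits $\ell=1,2,\dots$. The ratios between lengths of the induced intervals are uniformly bounded, and the matrix between consecutive visits is positive. If $x$ is in the base of a tower of height $h$ and $1\le k\le h$, then
$$|S_k(f^{\rm p})'(x)|\le C\big(h+1/\rho_k(x)\big).$$

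Let $H_\ell$ be the largest height at the $\ell$-th visit. By positivity, every tower at visit $\ell+1$ runs through all towers at visit $\ell$. So it has height at least $H_\ell$, and $H_{\ell+2}\ge2H_\ell$. The floors at visit $\ell$ have length $O(1/H_\ell)$. Moreover $\log(H_{\ell+1}/H_\ell)\le Y_\ell$, where $Y_\ell$ is the logarithm of the norm of the induced matrix. The sequence $(Y_\ell)$ is stationary, ergodic and integrable.

**(R2)** ([FKU, §8.3, §5.3 and §4.2].) There are such sets $E_1,E_2,\dots$ with the following property. The $i$-th visit to $E_\ell$ produces a tower by intervals, of height $h_{\ell,i}$, whose measure tends to $1$ as $\ell\to\infty$, uniformly in $i$. Let $a_{\ell,i}$ be the value of $S_{h_{\ell,i}}f$ at the midpoint of its base. For any choice of one visit $i(\ell)$ to each $E_\ell$, at increasing induction times, there is a subsequence along which
$$T^f_{a_{\ell,i(\ell)}}\longrightarrow\int T^f_{-s}\,dP(s)$$
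in the weak operator topology, where $P$ is a probability measure with exponential tails.

Discarding finitely many $\ell$, we assume that all these towers have measure at least $1/2$. The midpoints of their floors are then $1/(2h_{\ell,i})$-separated and at distance at least $1/(4h_{\ell,i})$ from $\Sigma$. Hence $a_{\ell,i}\asymp h_{\ell,i}$.

For fixed $\ell$, the matrices between visits are again positive, so $h_{\ell,i+2}\ge2h_{\ell,i}$. The ergodic theorem gives $\log h_{\ell,i}=O(i)$.

### 7.2. The dimension deficit

*Proof of Theorem 4(1).* If $\{\underline{\dim}\ge1\}$ had positive measure, the restriction of $\sigma$ to it would be a spectral measure vanishing on all sets of Hausdorff dimension less than $1$. So it suffices to show that, for each unit vector $g$, the measure $\sigma_g$ charges such a set. We may assume that $\sigma_g$ has no atoms.

*Step 1: large correlations at a positive proportion of scales.* We claim that for some $\ell$ and all large $i$,
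$$\sup_{|s|\le\ell}\big|\langle g\circ T^f_{a_{\ell,i}+s},g\rangle\big|\ge1/\ell .$$
Otherwise we can choose visits $i(\ell)$, at increasing times, that violate this. Then (R2) gives $\int e^{is\theta}\hat P(\theta)\,d\sigma_g(\theta)=0$ for all $s$, so $\hat P=0$ $\sigma_g$-a.e. But $\hat P$ is analytic and $\hat P(0)=1$, so it has countably many zeros. This contradiction proves the claim.

Restricting $i$ to an arithmetic progression, we obtain $0<\gamma<1$ and times $t_k\ge1$ with $3t_k\le t_{k+1}$ and $t_k\le C^k$, together with $\zeta_k$ of modulus one, such that
$$\int\operatorname{Re}(\zeta_ke^{it_k\theta})\,d\sigma_g\ge\gamma .$$

*Step 2: a Riesz product.* This step is classical; compare [Ly]. Let
$$W_m(\theta)=\sum_{k\le m}\operatorname{Re}(\zeta_ke^{it_k\theta}),\qquad F_m=\{W_m\ge\gamma m/2\}.$$
Then $\sigma_g(F_m)\ge\gamma/2$, so $F=\limsup F_m$ has $\sigma_g(F)\ge\gamma/2$.

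The positive function $\prod_{k\le m}\big(1+\frac\gamma8\operatorname{Re}(\zeta_ke^{it_k\theta})\big)$ has constant term $1$ and no other frequency in $(-\frac12,\frac12)$. So its integral over a fixed bounded interval is bounded uniformly in $m$. On $\{W_m\ge\gamma m/4\}$ it is at least $e^{\gamma^2m/64}$.

For large $m$, that set contains the $1/t_m$-neighbourhood of $F_m$. So, within a bounded interval, $F_m$ is covered by $O(t_me^{-\gamma^2m/64})$ intervals of length $1/t_m$. Since $t_m\le C^m$, the set $F$ has Hausdorff dimension less than $1$. ∎

### 7.3. High frequencies

We now assume the hypotheses of Theorem 4(2), and rescale time so that $\int f=1$. Fix a small $\varepsilon>0$, let $K$ be a large integer, and put $L=K^\varepsilon$. The constants $C$ below depend only on $T$ and $f$.

**7.3.1. Regular scales.**

**Lemma 7.1** (size of the shear). *If $K$ is large, then for a set of integers $\nu$ of lower density at least $1-\varepsilon$, the scale $N=K^\nu$ is regular in the following sense. For all $N\le n\le3KN$ and $y>0$,*
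$$\operatorname{Leb}\Big\{\max_{k\le n}|S_kf'|>L^2n\Big\}\le\frac CL,\qquad \operatorname{Leb}\{|S_nf'|\le y\}\le\frac{CLy}n.\tag{7.1}$$

*Proof.* Consider those $N$ for which $H_{\ell+1}\le L^{1/10}H_\ell$ whenever $[H_\ell,H_{\ell+1}]$ meets $[N/K,K^2N]$. An index $\ell$ with $Y_\ell>\frac\varepsilon{10}\log K$ excludes at most $CY_\ell/(\varepsilon\log K)$ values of $\nu$. Only indices $\ell\le C\nu\log K$ matter for the first $\nu$ scales. By the ergodic theorem, the excluded $\nu$ have upper density at most
$$C\varepsilon^{-1}\,\mathbb E\big[Y_1;\ Y_1>\tfrac\varepsilon{10}\log K\big].$$
This is less than $\varepsilon$ for large $K$. We prove (7.1) for the remaining large $N$.

For the first bound, take the least $\ell$ with $H_{\ell-1}\ge n$. Then $H_\ell\le L^{1/5}n$, and an orbit segment of length $n$ meets at most two consecutive columns of visit $\ell$. Outside a set of measure $C/L$, the orbit stays $1/(LH_\ell)$ away from $\Sigma$ during the times $[-H_\ell,2H_\ell]$. There, (R1) gives $|S_k(f^{\rm p})'|\le CLH_\ell\le L^2n/2$. Markov's inequality handles the integrable function $f_0'$.

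For the second bound, take the greatest $\ell$ with $2H_{\ell+1}\le n$. Then $H_\ell\ge n/(2L^{1/5})$. Every orbit segment of length $n$ contains a full column of visit $\ell+1$, so it meets every floor of visit $\ell$. It therefore comes within $C/H_\ell$ of a singularity, on a side where $f''\ge B^{-1}\rho^{-2}$. Hence
$$S_nf''\ge cH_\ell^2-Bn\ge c'n^2/L .$$
Summing over the at most $dn$ continuity intervals of $S_nf'$ gives the bound. ∎

**7.3.2. Almost orthogonality of time blocks.**

**Lemma 7.2.** *For $K$ large there is $R$ with the following property. Let $|\theta_0|\ge R$, and let $g$ be a unit vector with $\sigma_g$ carried by $[\theta_0,\theta_0+1]$. For all large regular $N$ there are commuting orthogonal projections $\Pi_0,\dots,\Pi_{K-1}$ such that*
$$\sum_j\Pi_j\le L^5,\qquad \frac1N\int_{jN}^{(j+1)N}\big\|(1-\Pi_j)(g\circ T_t^f)\big\|^2dt\le C\varepsilon .$$

*Proof.* The parameters are chosen in the order $\varepsilon$, $K$, $\theta_0$, $g$, $N$.

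*Step 1: good points.* Put $\xi_j=S_{jN}f'$. Call $x$ *$j$-good* if the following hold.

- (a) $|S_kf'(x)-\xi_j(x)|\le6L^2N$ for all $k\ge0$ in $[(j-1)N,(j+2)N]$.
- (b) At most $L^5$ indices $0\le i<K$ satisfy $|\xi_i(x)-\xi_j(x)|\le18L^2N$.
- (c) We have $\rho_{2KN}(x)\ge(LKN)^{-1}$, $\ S_{2KN}(\rho^{-2})(x)\le(LKN)^2$ and $\max_{k\le2KN}|S_kf'(x)|\le2L^2KN$.
- (d) Any point $(x,s)$, flowed for any time in $[jN,(j+1)N]$, crosses the roof between $(j-1)N$ and $(j+2)N$ times.

By the first bound in (7.1) and Markov's inequality, (a) and (c) fail on a set of measure at most $C/L$. By the second bound, the mean number of indices in (b) is at most $CL^3\log K$, so (b) also fails on a set of measure at most $C/L$. By the ergodic theorem, (d) fails on a set whose measure tends to $0$ as $N\to\infty$.

*Step 2: the projections.* Cut the base into equal cells $\Delta$ of length $w\asymp|\theta_0|^{-2/3}/N$. Call a cell $j$-good if it contains a $j$-good point. By (c), the following hold on such a cell for all $k\le2KN$, once $R$ is large:

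- $T^k$ is a translation, and $S_kf'$ varies by at most $N$;
- $S_kf$ varies by $o(1)$;
- $\theta_0S_kf$ is within $o(1)$ of its tangent at the good point.

Here $o(1)$ denotes a quantity that tends to $0$ as $|\theta_0|\to\infty$, uniformly in $N$ and $g$.

On each horizontal segment $\Delta\times\{s\}$ lying under the roof, expand functions in the basis $e^{-ipx}$, $p\in2\pi\mathbb Z/w$. If $\Delta$ is $j$-good, let $\Pi_j$ keep the modes with
$$|p/\theta_0-\xi_j(\Delta)|\le8L^2N,$$
where $\xi_j(\Delta)$ is the value at the midpoint of $\Delta$. Let $\Pi_j$ annihilate everything else. These projections commute, and (b) shows that no mode is kept by more than $L^5$ of them.

*Step 3: approximating $g$.* The function $e^{-i\theta_0s}g(x,s)$ has $s$-derivative of norm at most $1$. Average it over vertical intervals of length $\varepsilon$. Discard the incomplete top layer, whose mass is $O(\varepsilon)$ by the one-dimensional Sobolev inequality. Then approximate in $x$ by step functions.

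This gives $g_1$ with $\|g-g_1\|^2\le C\varepsilon$, such that $e^{-i\theta_0s}g_1$ is constant on finitely many disjoint rectangles of height $\varepsilon$ and vanishes elsewhere. It is enough to prove the integral estimate for $g_1$.

*Step 4: the estimate.* Let $X_j$ be the complement of the union of the segments $\Delta\times\{s\}$ under the roof with $\Delta$ $j$-good. For $K$ and then $N$ large, $X_j$ has measure at most $\varepsilon$. By the mean ergodic theorem for $|g_1|^2$, its contribution to the time average is at most $C\varepsilon$ for large $N$.

Fix $t\in[jN,(j+1)N]$ and a $j$-good segment. Suppose that $T_t^f$ sends one of its points into a rectangle, farther than $w$ from the vertical sides and farther than $o(1)$ from the horizontal sides. By Step 2, the whole segment is then sent into that rectangle.

The $j$-good segments for which this does not happen meet the support of $g_1\circ T_t^f$ only through these thin boundary layers. They contribute at most $C\varepsilon$ if $R$ is large in terms of $\varepsilon$ and $K$, and $N$ is large in terms of $g_1$.

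On each remaining segment, $g_1\circ T_t^f$ is a constant multiple of $e^{-i\theta_0S_kf(x)}$, with $k$ in the range given by (d). Up to relative error $o(1)$, this is a plane wave $e^{-ip_0x}$. By (a),
$$|p_0/\theta_0-\xi_j(\Delta)|\le7L^2N .$$
So the proportion of its squared norm in the modes discarded by $\Pi_j$ is $O\big((|\theta_0|Nw)^{-1}\big)=O(|\theta_0|^{-1/3})$. This is at most $\varepsilon$ for large $R$. ∎

**7.3.3. Final arguments.**

*Proof of Theorem 4(2).* Let $g$ and $N$ be as in Lemma 7.2. Put
$$\Phi_j(\theta)=\int_{jN}^{(j+1)N}e^{-i\theta t}g\circ T^f_t\,dt,\qquad p_N(\theta)=\frac{\|\Phi_0(\theta)\|^2}{2\pi N}.$$
Then $p_N$ is the convolution of $\sigma_g$ with the Fejér kernel at scale $1/N$, and $\|\Phi_j\|=\|\Phi_0\|$ for all $j$.

Write $\Phi_j=\Pi_j\Phi_j+(1-\Pi_j)\Phi_j$. The first parts satisfy $\|\sum_j\Pi_j\Phi_j\|^2\le L^5\sum_j\|\Phi_j\|^2$. The second parts are controlled by Plancherel's theorem and Lemma 7.2. Hence
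$$p_{KN}\le2L^5p_N+e,\qquad\text{with }e\ge0\text{ and }\int e\le C\varepsilon.\tag{7.2}$$

Let $\mathcal Q_N$ be the grid of intervals of length $1/N$, and let $\operatorname{Ent}(N)$ be the entropy of $\sigma_g$ with respect to it. For $Q\in\mathcal Q_{KN}$, let $Q'\in\mathcal Q_N$ be the interval containing it. The standard bounds on the Fejér kernel and (7.2) give
$$\sigma_g(Q)\le C\int_Qp_{KN}\le\frac{CL^5}K\,\tilde\sigma(Q')+C\int_Qe,\qquad \tilde\sigma(Q')=\sum_{l\in\mathbb Z}\frac{\sigma_g(Q'+l/N)}{(1+|l|)^2}.$$

The intervals $Q$ for which the last term exceeds $\sigma_g(Q)/2$ have total mass at most $C\varepsilon$. Since $\sum_{Q'}\tilde\sigma(Q')\le C$, the intervals $Q'$ with $\tilde\sigma(Q')>L\sigma_g(Q')$ have total mass at most $C/L$. All other $Q$ satisfy $\sigma_g(Q)\le CL^6K^{-1}\sigma_g(Q')$. Therefore, for $K$ large,
$$\operatorname{Ent}(KN)-\operatorname{Ent}(N)=\sum_Q\sigma_g(Q)\log\frac{\sigma_g(Q')}{\sigma_g(Q)}\ge(1-C\varepsilon)\log K .$$
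Entropy increments are non-negative at all scales. Summing over the regular scales gives
$$\liminf_{\nu\to\infty}\frac{\operatorname{Ent}(K^\nu)}{\log K^\nu}\ge1-C\varepsilon.\tag{7.3}$$

Now suppose that $\overline{\dim}<\kappa$ on a subset of $[\theta_0,\theta_0+1]$ of positive measure. Then there are $r_0>0$ and a smaller set $F$, with $\sigma(F)>0$, such that $\sigma([\theta-r,\theta+r])\ge r^\kappa$ for all $\theta\in F$ and $r\le r_0$. So $F$ meets $O(N^\kappa)$ intervals of $\mathcal Q_N$.

Choose $g$ with $\sigma_g=\sigma|_F/\sigma(F)$. Then $\operatorname{Ent}(N)\le\kappa\log N+O(1)$, and (7.3) forces $\kappa\ge1-C\varepsilon$. This holds for every $|\theta_0|\ge R$, and $\varepsilon$ was arbitrary. ∎

## References

[AF] A. Avila, G. Forni, *Weak mixing for interval exchange transformations and translation flows*, Ann. of Math. 165 (2007).

[AFS] A. Avila, G. Forni, P. Safaee, *Quantitative weak mixing for interval exchange transformations*, Geom. Funct. Anal. 33 (2023).

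[BS] A. Bufetov, B. Solomyak, *Hölder regularity for the spectrum of translation flows*, J. Éc. polytech. Math. 8 (2021).

[CFKU] J. Chaika, K. Frączek, A. Kanigowski, C. Ulcigrai, *Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders*, Comm. Math. Phys. 381 (2021).

[CV] Y. Colin de Verdière, J. Vey, *Le lemme de Morse isochore*, Topology 18 (1979).

[CFS] I. Cornfeld, S. Fomin, Ya. Sinai, *Ergodic Theory*, Springer, 1982.

[Do] D. Dolgopyat, *On decay of correlations in Anosov flows*, Ann. of Math. 147 (1998).

[FFK] B. Fayad, G. Forni, A. Kanigowski, *Lebesgue spectrum of countable multiplicity for conservative flows on the torus*, J. Amer. Math. Soc. 34 (2021).

[FW] N. Fine, H. Wilf, *Uniqueness theorems for periodic functions*, Proc. Amer. Math. Soc. 16 (1965).

[Fo] G. Forni, *Twisted translation flows and effective weak mixing*, J. Eur. Math. Soc. 24 (2022).

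[FKU] K. Frączek, A. Kanigowski, C. Ulcigrai, *Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus*, arXiv:2505.13193.

[FL] K. Frączek, M. Lemańczyk, *On symmetric logarithm and some old examples in smooth ergodic theory*, Fund. Math. 180 (2003).

[Go] W. T. Gowers, *A new proof of Szemerédi's theorem*, Geom. Funct. Anal. 11 (2001).

[KOZ] A. Kanigowski, A. Okunev, R. Zelada, *Weak mixing for area preserving flows on surfaces*, arXiv:2602.15719.

[Ka] A. Katok, *Interval exchange transformations and some special flows are not mixing*, Israel J. Math. 35 (1980).

[Ko] A. Kochergin, *Mixing in special flows over a shifting of segments and in smooth flows on surfaces*, Mat. Sb. 96 (1975).

[LL] M. Lorenzo-Laguno, *Lower bounds on mixing rates for a class of mixing flows on surfaces*, arXiv:2606.26197.

[Ly] R. Lyons, *The measure of non-normal sets*, Invent. Math. 83 (1986).

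[Ra] D. Ravotti, *Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces*, Ann. Henri Poincaré 18 (2017).

[St] R. Strichartz, *Fourier asymptotics of fractal measures*, J. Funct. Anal. 89 (1990).

[Ts] M. Tsujii, *Decay of correlations in suspension semi-flows of angle-multiplying maps*, Ergodic Theory Dynam. Systems 28 (2008).

[U1] C. Ulcigrai, *Weak mixing for logarithmic flows over interval exchange transformations*, J. Mod. Dyn. 3 (2009).

[U2] C. Ulcigrai, *Absence of mixing in area-preserving flows on surfaces*, Ann. of Math. 173 (2011).

[Zo] A. Zorich, *How do the leaves of a closed 1-form wind around a surface?*, in Pseudoperiodic Topology, Amer. Math. Soc., 1999.
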